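\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\zz{\mathbf Z}\def\qq{\mathbf Q}\def\cc{\mathbf C}
\def\Griff{\mathrm{Griff}}\def\CH{\mathrm{CH}}\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}\def\Om{\widetilde\Omega}
\def\fin{\mathrm{fin}}\def\ab{\mathrm{ab}}
\def\oo{\mathcal O}\def\fY{\mathfrak Y}\def\fU{\mathfrak U}

\begin{document}
\title{Free summands of the Griffiths group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the very general fibre of any smooth projective family of complex
varieties, the varying transcendental part of the Abel--Jacobi image is
shown to be free abelian modulo torsion. Consequently the Griffiths group
of a very general quintic threefold has a free summand of infinite rank,
and is infinite modulo every prime.
\end{abstract}

Let $\Griff^r(X)$ denote the Griffiths group of a smooth complex projective
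variety $X$, the group of homologically trivial cycles of codimension $r$
modulo algebraic equivalence. It is countable, and its structure has been
in question since Griffiths~\cite{gr} found elements of infinite order on a
very general quintic threefold. Clemens~\cite{cl} proved that the rank is
infinite in that case, as did Nori~\cite{no} for abelian threefolds, Albano
and Collino~\cite{ac} for cubic sevenfolds, and Voisin~\cite{vo} for
non-rigid Calabi--Yau threefolds. Bloch and Esnault~\cite{be} showed that
the group need not be divisible. Following Schoen~\cite{sn} and Rosenschon
and Srinivas~\cite{rs}, Totaro~\cite{to} proved that for a very general
principally polarized abelian threefold it is infinite modulo every prime,
and suggested extending the method to other varieties. Diaz~\cite{di} and
Scavia~\cite{sc} have results of this kind for products of elliptic curves.

None of these properties yields a nonzero homomorphism to $\zz$. An
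infinite direct sum of copies of the rationals with squarefree denominator
has all of them and admits no such homomorphism. To our knowledge it has
remained open whether any Griffiths group has an infinite cyclic summand,
and whether that of the quintic is infinite modulo a prime. The following
answers both questions. We write $\zz^\infty$ for the free abelian group of
countably infinite rank.

\begin{theorem}\label{summand}
Let $X$ be a very general member of one of the following families.
\begin{enumerate}
\item[\rm(i)] Quintic threefolds, or the deformations of any non-rigid
Calabi--Yau threefold (with $h^{1,0}=h^{2,0}=0$); here $r=2$.
\item[\rm(ii)] Principally polarized abelian threefolds; here $r=2$.
\item[\rm(iii)] Cubic sevenfolds; here $r=4$.
\end{enumerate}
Then $\Griff^r(X)$ and the Chow group $\CH^r(X)$ each have $\zz^\infty$ as
a direct summand. Both are therefore infinite modulo every prime.
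\end{theorem}

This follows from a result about all families. Let $\mathcal X\to S$ be a
smooth projective morphism with connected fibres, where $S$ is a smooth
connected complex variety, and let $X$ be the fibre over $s$. Throughout,
$m=2r-1$ and $H=H^m(X,\qq(r))$. A sub-Hodge structure of $H$ has
\emph{level one} if, before twisting, it has no types other than $(r,r-1)$
and $(r-1,r)$. Let $H^\ab$ be the largest such. Let $H^\fin$ be the space of
vectors with finite orbit under $\pi_1(S,s)$, and put $W=H^\ab+H^\fin$.
Divide the intermediate Jacobian $J^r(X)$ by the subtorus corresponding to
$W$. The Abel--Jacobi map to this quotient kills algebraically trivial
cycles, and we let $A(X)$ be the image of $\Griff^r(X)$.

\begin{theorem}\label{free}
For very general $s$, the group $A(X)$ is free abelian modulo torsion. If
moreover $W=0$ and every finite index subgroup of $\pi_1(S,s)$ acts
absolutely irreducibly on $H$, then the torsion subgroup of $A(X)$ is
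finite.
\end{theorem}

For a very general quintic threefold or cubic sevenfold, the whole
Abel--Jacobi image is thus the direct sum of $\zz^\infty$ and a finite
group. Here \emph{very general} means outside a countable union of analytic
subsets of positive codimension. Theorem~\ref{summand} then also holds in
the Zariski sense, since all fibres that are generic over a fixed countable
field of definition are conjugate under automorphisms of $\cc$.

\begin{proof}[Proof of Theorem \ref{summand}]
We check that $A(X)$ has infinite rank. In case (i), the derivatives of
$H^{3,0}$ span $H^{2,1}$, so a rational subvariation containing $H^{3,0}$
is everything. By semisimplicity the variation is irreducible. Its period
map is not constant and it does not have level one, so $W=0$. The
Abel--Jacobi image has infinite rank by \cite{cl} and
\cite[Theorem 4]{vo}.

For cubic sevenfolds, as for quintics, the monodromy is Zariski dense in
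the symplectic group \cite[4.4.1]{dw}. Since $h^{5,2}=1$ we again have
$W=0$, and the Abel--Jacobi image has infinite rank by \cite[\S1]{ac}.

In case (ii), $H/W$ is the primitive cohomology. Pullbacks of Ceresa cycles
by isogenies have infinite order in $A(X)$ \cite{ce,ha}. As two-valued
normal functions on Siegel space they change sign around translates of the
hyperelliptic divisor, giving infinitely many distinct
characters~\cite{no}. Those with distinct characters are linearly
independent.

By Theorem~\ref{free}, $\Griff^r(X)$ maps onto $\zz^\infty$, and a
surjection onto a free abelian group splits. The group $\CH^r(X)$ maps onto
a group containing $\zz^\infty$ with finitely generated quotient. Dividing
by a suitable finitely generated subgroup leaves $\zz^\infty$, so
$\CH^r(X)$ splits in the same way.
\end{proof}

The proof of Theorem~\ref{free} needs three lemmas. The idea of combining
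$p$-adic Hodge theory with Galois conjugation to prevent divisibility is
due to Bloch and Esnault~\cite{be}, who assumed ordinary reduction. Farb,
Kisin and Wolfson~\cite{fkw} used prismatic cohomology to replace
ordinarity by good reduction at a large prime. The first lemma is a bound
in the same spirit that holds at every prime and in every codimension. The
passage from Kummer theory to freeness follows the pattern of Larsen's
theorem on abelian varieties~\cite{la}.

If $Z$ is a closed subset of codimension at least $r$ in a smooth
projective variety $Y$ over an algebraically closed field of characteristic
zero, and $U=Y\setminus Z$, purity gives an exact sequence
\begin{equation}\label{purity}
0\to H^m(Y)(r)\to H^m(U)(r)\xrightarrow{\rm res}
\{\text{codimension $r$ cycles on }Z\}\to H^{2r}(Y)(r).
\end{equation}
This holds with integral or rational, Betti or $p$-adic coefficients.
Enlarging $Z$ is injective on $H^m(U)$, and we do so without comment when
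adding classes.

Now let $Y$ be smooth, projective and geometrically connected over a finite
extension $L$ of $\qq_p$, with absolute Galois group $G_L$. Normalize
$|p|=1/p$. The space $V=H^m(Y_{\bar L},\qq_p(r))$ has the Hodge--Tate
decomposition~\cite{fa}
$$V\otimes\cc_p=\bigoplus_i H^{m-i}(Y,\Omega^i)\otimes_L\cc_p(r-i).$$
Let $\theta$ be the projection onto the sum $V^+$ of the terms with $i>r$.
Give $V^+$ the norm whose unit ball is the $\oo_{\cc_p}$-span of
$\theta(H^m(Y_{\bar L},\zz_p(r)))$. By Tate~\cite{ta}, the continuous $H^0$
and $H^1$ of any open subgroup of $G_L$ with values in $V^+$ vanish.

Let $U\subset Y_{\bar L}$ be as in \eqref{purity} and let
$x\in H^m(U,\qq_p(r))$. On a small open subgroup of $G_L$, the map
$g\mapsto gx-x$ is a cocycle with values in $V$. Hence there is a unique
$\theta(x)\in V^+$ with
$$\theta(gx-x)=g\theta(x)-\theta(x).$$
This is the only linear extension of $\theta$ to $H^m(U,\qq_p(r))$ that is
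equivariant for an open subgroup. It kills every vector with open
stabilizer.

\begin{lemma}\label{bound}
There is a constant $\kappa\ge1$ such that $\|\theta(x)\|\le\kappa$ for all
$U$ and all $x\in H^m(U,\zz_p(r))$. If $Y$ has a smooth projective model
over $\oo_L$ with torsion-free Hodge cohomology, one can take
$\kappa=p^{m/(p-1)}$.
\end{lemma}

\begin{proof}
We may enlarge $L$. By \cite[Theorem 6.5]{dj} there is an alteration
$h\colon Y'\to Y$ such that $Y'$ has a projective strictly semistable
model. The class of the cocycle $gx-x$ is the \'etale Abel--Jacobi
invariant of ${\rm res}(x)$. It depends only on the class of this cycle in
$\CH^r\otimes\zz_p$, and it commutes with pullback \cite[\S9]{ja}. So there
is an integral class $x'$ on some $U'\subset Y'_{\bar L}$, as in
\eqref{purity}, with $gx'-x'=h^*(gx-x)$ on an open subgroup. Then
$\theta(x')=h^*\theta(x)$, and $h^*$ is injective on $V^+$. We may thus
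assume that $Y$ itself has a semistable model. For the second assertion we
use the given smooth one.

Let $\fY$ be the $p$-adic completion of the model over $\oo_{\cc_p}$, and
let $\nu$ be the map from the pro-\'etale site of its generic fibre to the
\'etale site of $\fY$. Assume that $\xi=\zeta_p-1$ lies in $L$, and put
$\Om=L\eta_\xi R\nu_*\widehat\oo^+$. We use three facts, all compatible
with the Galois action.
\begin{enumerate}
\item[(a)] The $i$th cohomology sheaf of $\Om$ is the locally free sheaf
$\Omega^i_{\log}\{-i\}$, where the twist $\{-i\}$ becomes the Tate twist on
inverting $p$ \cite[Theorem 8.3]{bms}, \cite[Theorem 4.11]{ck}.
\item[(b)] There are natural maps in both directions between
$\tau_{\le m}\Om$ and $\tau_{\le m}R\nu_*\widehat\oo^+$ whose composites
are multiplication by $\xi^m$ \cite[Lemma 6.9]{bms}.
\item[(c)] The kernel and cokernel of
$H^m(Y_{\cc_p},\zz_p)\otimes\oo_{\cc_p}\to H^m(Y_{\cc_p},\widehat\oo^+)$
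are killed by the maximal ideal of $\oo_{\cc_p}$ (\cite[Theorem 5.1]{sz},
after passing to the limit).
\end{enumerate}
For an open $\fU\subset\fY$ with generic fibre $\fU_\eta$, (b) gives a
natural map
$$\psi_\fU\colon H^m(\fU_\eta,\zz_p(r))\to H^m(\fU,\Om)(r)\to
H^m(\fU,\tau_{>r}\Om)(r).$$
Put $M=H^m(\fY,\tau_{>r}\Om)(r)$. By (a) it is finitely generated over the
coherent ring $\oo_{\cc_p}$. After inverting $p$ and twisting by $r$, the
cohomology groups of $\tau_{\le r}\Om$ are iterated extensions of the
$\cc_p(j)$ with $j\ge0$, and those of $\tau_{>r}\Om$ of the $\cc_p(j)$ with
$j<0$. These semilinear representations are pairwise non-isomorphic. By
(b), (c) and the long exact sequence of the truncation, $\psi_\fY$
therefore identifies $M[1/p]$ with $V^+$ in such a way that
$\psi_\fY=\theta$.

Given $U=Y_{\bar L}\setminus Z$, let $Z_0$ be the special fibre of the
closure of $Z$, and put $\fU=\fY\setminus Z_0$. Then $\fU_\eta$ lies in the
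analytification of $U$, and by flatness $Z_0$ has codimension at least $r$
in the special fibre. The special fibre is Cohen--Macaulay, so the
cohomology of its vector bundles with supports in $Z_0$ vanishes in degrees
less than $r$. The same holds for $\Omega^i_{\log}/p^n$, by d\'evissage
over a finite extension of $L$ and flat base change. It then holds for
$\Omega^i_{\log}$, by taking the derived limit over $n$.

It follows that $R\Gamma_{Z_0}(\fY,\tau_{>r}\Om)$ lies in degrees at least
$r+(r+1)=m+2$, and so
$$H^m(\fU,\tau_{>r}\Om)(r)=M.$$
Thus $\psi_\fU$ gives an extension of $\theta$ to $H^m(U,\qq_p(r))$ that is
equivariant for an open subgroup. By uniqueness it is the one defined
above. So $\theta(x)$ lies in the image of $M$, a bounded set that does not
depend on $U$.

Suppose finally that the model is smooth with torsion-free Hodge
cohomology. The differentials in the spectral sequence from (a) join terms
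with different twists. They vanish after inverting $p$, and hence vanish.
So $H^m(\fY,\Om)(r)\to M$ is onto. By (b) and (c), $\varepsilon\xi^mM$ maps
into the unit ball whenever $|\varepsilon|<1$. We can therefore take
$\kappa=|\xi|^{-m}=p^{m/(p-1)}$.
\end{proof}

We return to the family, and may assume $\dim S>0$. Choose an algebraically
closed field $k\subset\cc$, of finite transcendence degree over $\qq$, over
which the family is defined. Take $s$ generic over $k$, and let $K$ be the
algebraic closure of $k(S)$ in $\cc$. Let $\mathcal Z$ be the countable
group of homologically trivial cycles of codimension $r$ on $X_K$. It maps
onto $\Griff^r(X)$, because every component of the Hilbert scheme of $X_K$
has a $K$-point.

For $z\in\mathcal Z$ choose $e_z\in H^m(X\setminus|z|,\zz(r))$ with residue
$z$. The cycle spreads out over a connected \'etale neighbourhood $S'$ of
$s$ defined over $k$. After shrinking $S'$, the space $E_z=H+\qq e_z$ is
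the fibre of a variation of mixed Hodge structure. The cocycle
$\gamma\mapsto\gamma e_z-e_z$ defines a class
$$c(z)\in H^1(\pi_1(S'),H),$$
which is additive in $z$. A smaller neighbourhood has a fundamental group
with image of finite index. So passing to it changes neither $H^\fin$ nor
the vanishing of such classes, and we do this freely. Recall also that the
monodromy on $H$ is semisimple \cite[4.2.6]{dh}.

We require $s$ to be Hodge generic for $\End(H)$ and for the quotients of
all the variations $E_z$ by subvariations of $H$. That is, Hodge classes at
$s$ are to remain Hodge under all parallel transports. There are only
countably many of these variations, so a very general $s$ qualifies. The
space $W$ then defines a subvariation, and $H/W$ has no nonzero vector with
finite orbit. We have the standard equivalence (compare~\cite{ch})
\begin{equation}\label{torsion}
z\text{ has finite order in }A(X)\iff
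c(z)\text{ vanishes in }H^1(\pi_1(S'),H/W).
\end{equation}
Indeed, for $z\ne0$ the left side says that $E_z/W$ splits as a mixed Hodge
structure \cite[\S9]{ja}. In that case the Hodge class with residue $z$ is
unique, and so it is invariant under monodromy. Conversely, an invariant
vector with residue $z$ spans the invariants of $E_z/W$. These form a mixed
Hodge substructure by the theorem of the fixed part \cite[4.19]{stz}.

We shall use Andr\'e's motives~\cite{an}. They form a semisimple Tannakian
category, whose morphisms, the \emph{motivated} correspondences, are built
from algebraic correspondences and inverses of Lefschetz isomorphisms. Call
a subspace of cohomology \emph{motivic} if it is the Betti realization of a
submotive. The motivated endomorphisms of $H$ form a finite dimensional
semisimple $\qq$-algebra, and they are all defined over one finitely
generated subfield of $K$. They act on the $p$-adic and the Hodge
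cohomology of $X_K$. These actions are compatible with the Hodge and
Hodge--Tate decompositions, since both decompositions respect algebraic
correspondences.

By the global invariant cycle theorem \cite[4.1.1]{dh}, $H^\fin$ is the
image of the cohomology of a smooth projective variety, and so is motivic.
Let $H_0\subset W$ be the sum of $H^\fin$ and all motivic subspaces of
level one. Put $\bar H=H/H_0$. Let $\Lambda\subset\bar H$ be the image of
integral cohomology, and let $B$ be the algebra of motivated endomorphisms
of $\bar H$.

After replacing $S$ by a neighbourhood, we may assume that the family is
defined over a finitely generated field $k_0$ with algebraic closure $k$,
and that all motivated endomorphisms of $H$ are defined over $K_0=k_0(S)$.
Put $G=\Gal(K/K_0)$. Any embedding $\iota\colon K\to\bar\qq_p$ takes $K_0$
into a finite extension $L$ of $\qq_p$. It gives a continuous map
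$G_L\to G$ and a variety $Y$ over $L$. Let $\kappa_\iota$ be the least
constant in Lemma~\ref{bound} for this $Y$.

Let $V_\iota^+$ be the quotient of $V^+$ by the span of $\theta(H_0)$, and
let $\theta_\iota$ be the map to it induced by $\theta$. The unit ball of
the quotient norm is spanned by $\theta_\iota(\Lambda)$. The map
$\theta_\iota$ is bounded by $\kappa_\iota$ on integral classes, and it
kills vectors that are fixed modulo $H_0\otimes\qq_p$ by an open subgroup
of $G$. The algebra $B$ acts on $V_\iota^+$, and we write $\|b\|_\iota$ for
the operator norm. None of this changes when $K_0$ is enlarged.

\begin{lemma}\label{lattice}
The set of $b\in B$ with $\|b\|_\iota\le\kappa_\iota$ for all $p$ and all
$\iota$ is contained in a finitely generated subgroup of $B$.
\end{lemma}

\begin{proof}
Let $\bar H^+$ be the part with $i>r$ of the Hodge cohomology of the motive
$\bar H$, a vector space over $K$. If $b$ kills $\bar H^+$, then $b\bar H$
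is a motive of level one, and it is zero by semisimplicity and the
definition of $H_0$. So $B$ acts faithfully on $\bar H^+$. For each field
factor $F$ of the centre of $B$, some embedding $F\to K$ therefore occurs
in $\bar H^+$. Let $E\subset K$ be a number field containing the images of
these embeddings. We may assume $E\subset K_0$.

By Noether normalization, $X$ has a smooth projective model with locally
free Hodge cohomology over a subring of $K_0$ that is finite over
$\oo_E[1/D][t_1,\dots,t_q]$. Here $D$ is a positive integer and the $t_j$
are a transcendence basis of $K_0$. For each embedding $E\to\bar\qq_p$,
choose an extension $\iota$ to $K$ that sends the $t_j$ to algebraically
independent elements of $\zz_p$. Let $\Sigma_p$ be the finite set of these
extensions. By Lemma~\ref{bound},
$$\kappa_\iota<p\qquad\text{for }\iota\in\Sigma_p,\ p\nmid D,\ p>2r.$$

As a $B$-module, $V_\iota^+$ is isomorphic to
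$\bar H^+\otimes_{K,\iota}\cc_p$. Hence every embedding of every $F$ into
$\bar\qq_p$ occurs in $\bigoplus_{\iota\in\Sigma_p}V_\iota^+$. The centre
of the semisimple algebra $B\otimes\qq_p$ acts faithfully on this sum, and
so the whole algebra does. Thus
$\|b\|=\max_{\iota\in\Sigma_p}\|b\|_\iota$ is a submultiplicative norm on
$B\otimes\qq_p$. In particular our set is $p$-adically bounded for every
$p$.

Let $\oo\subset B$ be the order preserving $\Lambda$, and put
$\oo_p=\oo\otimes\zz_p$. The elements of $\oo_p$ have norm at most $1$.
Those of norm less than $1$ are topologically nilpotent and form a
two-sided ideal. For almost all $p$ the ring $\oo/p\oo$ is semisimple, so
this ideal is $p\oo_p$. Every element outside $\oo_p$ then has norm at
least $p$. So our set lies in $\oo_p$ for almost all $p$, and the lemma
follows.
\end{proof}

Let $z_1,\dots,z_n\in\mathcal Z$. Replace $S$ by a neighbourhood over which
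they all spread out as above, and write $\pi=\pi_1(S,s)$ and $e_i=e_{z_i}$.
Let $I\subset\zz[\pi]$ be the two-sided ideal of elements that annihilate
both $H$ and the trivial module $\qq$. For $u\in I$ the class $ue_i$ has
residue zero and so lies in $H$. Let $P\subset H^n$ be the $\qq$-span of
the vectors $(ue_1,\dots,ue_n)$ with $u\in I$. It is stable under $\pi$.

\begin{lemma}\label{kummer}
A $\pi$-stable subspace $P'\subset H^n$ contains $P$ if and only if
$c=(c(z_1),\dots,c(z_n))$ vanishes in $H^1(\pi,H^n/P')$. The subspace $P$
is motivic.
\end{lemma}

\begin{proof}
The image of $c$ classifies an extension of $\qq$ by $H^n/P'$, and $I$
annihilates this extension exactly when $P\subset P'$. A split extension is
annihilated by $I$. Conversely, an extension annihilated by $I$ splits,
since the algebra $(\zz[\pi]/I)\otimes\qq$ is semisimple. This proves the
first assertion. By semisimplicity again, $P$ is the common kernel of the
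maps $H^n\to H$ in
$$R=\Big\{(\phi_1,\dots,\phi_n)\in\End_\pi(H)^n:\
\sum_i\phi_{i*}c(z_i)=0\Big\}.$$
It therefore suffices to show that $R$ is motivic in $\End(H)^n$.

Choose a smooth affine curve $T\to S$ through $s$ whose fundamental group
maps onto $\pi$. By the Leray spectral sequence,
$$H^1(\pi,H)\subset H^1(T,H)\subset H^{2r}(\mathcal X_T,\qq(r)),$$
and up to a fixed sign $c(z_i)$ is the class of the spread of $z_i$. Choose
smooth projective compactifications $Y_1$ of $\mathcal X_T$ and $Y_2$ of
$\mathcal X_T\times_T\mathcal X_T$ such that the projections extend to
$q_1,q_2\colon Y_2\to Y_1$. Let $\bar z_i$ be the closure of the spread of
$z_i$ in $Y_1$, and put $d=\dim X$.

A class $\omega\in H^{2d}(Y_2,\qq(d))$ restricts to $X\times X$ and gives
an element $\phi_\omega\in\End_\pi(H)$. Every element arises in this way,
by the global invariant cycle theorem. As a relative correspondence,
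$\omega$ acts on the Leray spectral sequence. So $\phi_{\omega*}c(z_i)$ is,
up to the same sign, the restriction to $\mathcal X_T$ of
$q_{2*}(\omega\cup q_1^*[\bar z_i])$. The kernel $\mathcal N$ of
restriction from $Y_1$ to $\mathcal X_T$ is a sum of Gysin images
\cite[8.2.8]{dh}, and so is motivic. Hence
$$(\omega_i)\mapsto\sum_i q_{2*}(\omega_i\cup q_1^*[\bar z_i])
\ \bmod\ \mathcal N$$
is a morphism of motives. The space $R$ is the image of its kernel under
the morphism of motives $(\omega_i)\mapsto(\phi_{\omega_i})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
We first note that \eqref{torsion} holds with $H_0$ in place of $W$.
Suppose that $c(z)$ vanishes modulo $W$, and apply Lemma~\ref{kummer} with
$n=1$. Then $P$ is a motivic subspace of $W$. A motivic complement to
$H^\fin$ in $P+H^\fin$ embeds in $W/H^\fin$ and so has level one. Thus
$P\subset H_0$, and $c(z)$ vanishes modulo $H_0$.

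By Pontryagin's criterion \cite[19.1]{fu}, a countable torsion-free abelian
group is free if its subgroups of finite rank are finitely generated. So
fix $z_1,\dots,z_n\in\mathcal Z$ that are linearly independent in
$A(X)\otimes\qq$, and suppose that $w\in\mathcal Z$ satisfies
$$w=\sum_i a_iz_i\quad\text{in }A(X)\otimes\qq,\qquad a_i\in\qq.$$
We must bound the denominators of the $a_i$ independently of $w$. We keep
the notation of Lemma~\ref{kummer}, and assume that the $z_i$ are defined
over $K_0$.

By \eqref{torsion} there are a neighbourhood $S'$ and a vector
$\alpha\in H$, both depending on $w$, such that
$$v=e_w-e,\qquad\text{where }e=\alpha+\sum_i a_ie_i,$$
is fixed modulo $H_0$ by $\pi_1(S')$. Pass to $p$-adic cohomology modulo
$H_0\otimes\qq_p$. The comparison of topological and \'etale fundamental
groups shows that $v$ is fixed by $\Delta=\Gal(K/k(S'))$. This group is
normal in an open subgroup $G'\subset G$ that fixes $w$. For $g\in G'$, the
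difference $gv-v$ lies in $\bar H\otimes\qq_p$ and is fixed by $\Delta$. It
is zero, since $\bar H$ has no nonzero vector with finite monodromy orbit.
So $v$ has open stabilizer in $G$.

For any $g\in G$ the vector $gv$ also has open stabilizer, and hence
$\theta_\iota(ge)=\theta_\iota(ge_w)$. The class $ge_w$ is integral on the
complement of the conjugate cycle $gw$, so
$\|\theta_\iota(ge)\|\le\kappa_\iota$. Each element of $\pi$ acts on the
$p$-adic cohomology of $X\setminus\bigcup|z_i|$ as some element of $G$
does. The ultrametric inequality now gives
\begin{equation}\label{key}
\|\theta_\iota(ue)\|\le\kappa_\iota
\qquad\text{for all }u\in\zz[\pi],\text{ all }p\text{ and all }\iota.
\end{equation}

By Lemma~\ref{kummer} there is a motivated projector of $\bar H^n$ onto the
image of $P$. A positive integer multiple of it is a matrix $(b_{ij})$ over
$B$ that carries $\Lambda^n$ into the image of $I\cdot(e_1,\dots,e_n)$.
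This matrix does not depend on $w$. Put $b_j(a)=\sum_i a_ib_{ij}$.

Given $j$ and $\lambda\in\Lambda$, choose $u\in I$ with
$ue_i=b_{ij}\lambda$ in $\bar H$ for every $i$. Since $u\alpha=0$, we have
$ue=b_j(a)\lambda$ in $\bar H$. The vectors $\theta_\iota(\lambda)$ span
the unit ball, so \eqref{key} gives $\|b_j(a)\|_\iota\le\kappa_\iota$. By
Lemma~\ref{lattice}, all the $b_j(a)$ lie in a fixed finitely generated
subgroup of $B$.

The linear map $a\mapsto(b_1(a),\dots,b_n(a))$ is injective on $\qq^n$.
Indeed, if $a\ne0$ were in its kernel, then $P$ would lie in
$\{x\in H^n:\sum a_ix_i\in H_0\}$. By Lemma~\ref{kummer},
$\sum a_ic(z_i)$ would vanish in $H^1(\pi,\bar H)$. By \eqref{torsion},
this contradicts the independence of the $z_i$. The denominators of the
$a_i$ are therefore bounded, which proves the first assertion.

For the second, assume $H\ne0$, take $n=0$, and let $w$ have finite order
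in $A(X)$. Then $e=\alpha$, and $e_w-\alpha$ is the Hodge class with
residue $w$. So the Abel--Jacobi invariant of $w$ is the torsion point
$\pm\alpha\in H/\Lambda$. By Burnside's theorem, the image of $\zz[\pi]$ in
$\End(H)$ contains $N\cdot\End(\Lambda)$ for some integer $N>0$. Given a
linear form $\ell\colon\Lambda\to\zz$ and $\lambda\in\Lambda$, apply
\eqref{key} to an element $u$ that acts as $x\mapsto N\ell(x)\lambda$. This
shows that the scalar $N\ell(\alpha)\in B$ belongs to the set of
Lemma~\ref{lattice}. The coordinates of $\alpha$ thus have bounded
denominators, and only finitely many torsion points occur.
\end{proof}

\noindent\textbf{Addendum}\quad The subspace $H^\ab$ has to be removed in
Theorem~\ref{free}, as Jacobians of curves show. We do not know whether
$H^\fin$ has to be, and the theorem says nothing about rigid varieties. Nor
does it describe the kernel of the Abel--Jacobi map. It shows that a
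divisible subgroup of $\Griff^r(X)$ has torsion image in $A(X)$, but it
does not decide whether such a subgroup can be nonzero.

\end{document}
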